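\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{rmk}{Remark}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{On the soliton resolution conjecture for the derivative nonlinear Schr\"odinger equation on elliptic backgrounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ling and Tang verified soliton resolution on elliptic backgrounds for a family of exact solutions to the derivative nonlinear Schr\"odinger (DNLS) equation. We decide the conjecture for the Cauchy problem, on every nondegenerate elliptic background. If the four branch points of the background are real, then every smooth, exponentially localized perturbation, of any size, generates a global solution with bounded derivatives. As $t\to\pm\infty$ this solution resolves, uniformly in space, into finitely many elliptic localized waves separated by slowly modulated copies of the background. Multiple eigenvalues, equal velocities and spectral singularities are allowed. If a branch point is not real, resolution fails for every nonzero smooth compactly supported perturbation, and for an open dense set of Schwartz perturbations, although it holds for the exact solutions. The proofs use a harmonic measure estimate for the Jost solutions and a classification of limits of translates.
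\end{abstract}

\section{Introduction}
This paper concerns the large-time behavior of solutions to the derivative nonlinear Schr\"odinger (DNLS) equation
\begin{equation}\label{DNLS}
\ii u_t+u_{xx}+2\ii\big(|u|^2u\big)_x=0,\qquad (x,t)\in\R^2,
\end{equation}
which are localized perturbations of an elliptic wave. The equation models Alfv\'en waves \cite{Mj} and is integrable \cite{KN}. Its solitons can be generated by Darboux transformations \cite{St,XHW,GLL}.

Much is known about exact solutions on elliptic backgrounds. For the NLS equation, multi-breathers and their asymptotics were obtained in \cite{FLT}. For \eqref{DNLS}, Chen, Pelinovsky and Upsal \cite{CPU} classified the periodic standing waves by the roots of a quartic polynomial in the squared spectral parameter. With the help of numerical computations, they found that a wave is spectrally stable exactly when these roots are real. Rogue waves on these backgrounds were constructed in \cite{CP}. The closest work to ours is that of Ling and Tang \cite{LT}. They expressed the $N$-fold Darboux transforms of an elliptic wave by sigma functions. For distinct velocities, they proved that such a solution tends to a single elliptic localized wave along each propagation direction and to a shifted background in between. They presented this as evidence for a soliton resolution conjecture on elliptic backgrounds. The Fokas--Lenells equation has since been treated in \cite{FTY}.

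The conjecture itself is about generic initial data, whereas the exact solutions form finite-dimensional families. For \eqref{DNLS} on the zero background, generic soliton resolution was proved in \cite{JLPS}; see \cite{YCF} for nonzero boundary conditions and \cite{WW} for soliton gases. Global well-posedness is known on the line and on the circle \cite{BP1,BP2}, and local well-posedness is known around bounded backgrounds \cite{MT}. On finite-gap backgrounds, the steepest descent method \cite{DZ} has been applied to the Toda lattice \cite{KT}, the KdV equation \cite{MLT} and the NLS equation \cite{FLYZ,MF}; see also \cite{GJZZ}. It was found in \cite{KT,MLT} that radiation makes the shift of the background vary continuously with $x/t$. Resolution must therefore be understood as local convergence to the \emph{family} of shifted backgrounds. Even this fails for the focusing NLS equation on a constant background \cite{BM}. We know of no previous result on global existence or resolution for general localized perturbations of the elliptic waves of \eqref{DNLS}.

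We prove that the conjecture holds if and only if the four roots are real. We call such backgrounds \emph{stable} and the others \emph{unstable}. Our contributions are the following.

On a stable background, all smooth exponentially localized data generate global solutions whose derivatives are uniformly bounded (Theorem \ref{thm:global}). Each solution has finitely many eigenvalues, with multiplicities $n_j$, velocities $v_j$ and decay rates $\beta_j$. Away from the windows
\[
\beta_j|\xi-v_jt|\le (n_j-1)\ln|t|+O(1),
\]
where $\xi$ is the coordinate moving with the background, the solution approaches the family of shifted backgrounds uniformly. Inside the windows it approaches elliptic localized solutions (Theorem \ref{thm:res}). There is no smallness or genericity assumption, and no transition region is excluded.

On an unstable background, the exact solutions still resolve in this uniform sense, even with repeated eigenvalues and equal velocities (Theorem \ref{thm:exact}). However, they are exceptional. For every nonzero compactly supported perturbation, and for generic Schwartz perturbations, a bounded global solution must fail to approach the shifted backgrounds along a whole interval of velocities (Theorem \ref{thm:fail}).

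We solve no Riemann--Hilbert problem. Our main object is the diagonal Green's function of the Lax pair, as in \cite{KV}. The new estimate comes from the mixed character of the Kaup--Newell problem. The Jost solutions are bounded pointwise on the positive part of the spectrum, and on the negative part they satisfy an identity with a sign. The latter part has harmonic measure less than one, so the two facts combine into a closed inequality. We then show that all limits of translates are reflectionless, in analogy with Remling's theorem \cite{Re}. In doing so we borrow from \cite{DZ} the splitting of the spectrum by the sign of the derivative of the phase. The negative result uses an argument of Poincar\'e--Perron type along rays.

Section 2 characterizes the Darboux transforms of standing waves. Section 3 describes the elliptic solutions and their spectrum, and Section 4 constructs the Jost solutions. Sections 5 and 6 prove global existence and resolution on stable backgrounds. Section 7 treats unstable backgrounds. Standard auxiliary facts are collected in the Appendix.

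\section{The Lax pair and the Darboux--B\"acklund transformation}
In this section we show that a solution which carries a rational Lax matrix is a Darboux transform of a standing wave. This will identify the large-time limits.

Fix $c\in\R$ and use the coordinates $(\xi,t)$, where $\xi=x-ct$. Put
\[
\zeta=\lambda^2,\qquad \nu=|u|^2,\qquad u^\sharp=\tfrac{\ii}{4}u_\xi+\big(\tfrac c4-\tfrac\nu2\big)u .
\]
Then \eqref{DNLS} reads $u_t=4u^\sharp_\xi$. It is the compatibility condition of
\begin{equation}\label{Lax}
\begin{aligned}
&\psi_\xi=U\psi,&& U=-2\ii\zeta\sigma_3+2\lambda Q,\qquad Q=\begin{pmatrix}0&\ii u\\ \ii\bar u&0\end{pmatrix},\\
&\psi_t=V\psi,&& V=(4\zeta-2\nu+c)U+2\ii\lambda\sigma_3Q_\xi ,
\end{aligned}
\end{equation}
where $\sigma_j$ are the Pauli matrices. The fundamental matrix $\Phi$ with $\Phi(0,0)=I$ is entire in $\lambda$ and has determinant one. If $\psi$ solves \eqref{Lax} at $\lambda$, then $\sigma_3\psi$ solves it at $-\lambda$ and $\sigma_2\bar\psi$ solves it at $\bar\lambda$. Thus $|\psi|$ is constant for real $\lambda$. For imaginary $\lambda$, the vector $\sigma_1\bar\psi$ is a solution and $|\psi_1|^2-|\psi_2|^2$ is constant.

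For $f,g\in\C^2$ we write
\[
[f,g]=f_1g_2-f_2g_1,\qquad
f\circ g=\begin{pmatrix}f_1g_2+f_2g_1&-2f_1g_1\\2f_2g_2&-f_1g_2-f_2g_1\end{pmatrix}.
\]
Then $\|f\circ g\|\le2|f||g|$ and $\Phi f\circ\Phi g=\Phi(f\circ g)\Phi^{-1}$. The matrix $f\circ g/[f,g]$ has eigenvectors $f,g$ with eigenvalues $1,-1$.

The slope $r=\psi_2/\psi_1$ satisfies the Riccati equation
\begin{equation}\label{Ric}
r_\xi=2\ii\lambda\bar u+4\ii\zeta r-2\ii\lambda ur^2 .
\end{equation}
This equation has a unique formal solution $\sum_{j\ge1}r_j\lambda^{-j}$. The $r_j$ are differential polynomials in $u,\bar u$, and
\begin{equation}\label{rj}
r_{2j+1}=-\tfrac12(4\ii)^{-j}\partial_\xi^j\bar u+\text{a polynomial in derivatives of order less than }j .
\end{equation}
In particular, bounds on all the $r_j$ imply bounds on all derivatives of $u$.

A \emph{standing wave} is a solution with $w_t=-16\ii\alpha w$, where $\alpha\in\R$. Its profile solves the second-order equation
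\begin{equation}\label{ODE}
w^\sharp_\xi=-4\ii\alpha w .
\end{equation}
For such a wave $V=-8\ii(L+\alpha\sigma_3)$, where
\begin{equation}\label{L}
L=\begin{pmatrix}l_\nu&-\lambda(\zeta w+w^\sharp)\\-\lambda(\zeta\bar w+\overline{w^\sharp})&-l_\nu\end{pmatrix},\qquad
l_\nu(\zeta)=\zeta^2+\big(\tfrac c4-\tfrac\nu2\big)\zeta-\alpha .
\end{equation}
We have $L_\xi=[U,L]$ and $L_t=[V,L]$, where brackets of matrices denote commutators. Hence $L^2=R(\zeta)I$ for a real polynomial
\[
R(\zeta)=\zeta^4+\tfrac c2\zeta^3+\dots+\alpha^2
\]
which is independent of $(\xi,t)$ and nonnegative for $\zeta\ge0$. In the notation of \cite{LT}, $c=-2s_1$, $\alpha=\alpha_4$ and $R(\lambda^2)=-P(\lambda)$.

We recall the two kinds of Darboux steps \cite{St,XHW,GLL}. Let $\varphi\neq0$ solve \eqref{Lax} at $\lambda_1$. A step of the \emph{first kind} has $\lambda_1^2\notin\R$. With $m=\lambda_1|\varphi_1|^2+\bar\lambda_1|\varphi_2|^2$, it is given by
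\begin{equation}\label{DT1}
T=\begin{pmatrix}A\zeta-|\lambda_1|^2&B\lambda\\-\bar B\lambda&\bar A\zeta-|\lambda_1|^2\end{pmatrix},\quad
A=\frac{\bar m}{m},\quad B=\frac{(\bar\lambda_1^2-\lambda_1^2)\varphi_1\bar\varphi_2}{m},\quad \tilde u=A^2u+2AB .
\end{equation}
A step of the \emph{second kind} has $\lambda_1^2<0$ and $|\varphi_1|=|\varphi_2|$. It is given by
\begin{equation}\label{DT2}
T=\begin{pmatrix}A\lambda&-\lambda_1\\-\lambda_1&\bar A\lambda\end{pmatrix},\qquad A=\frac{\varphi_2}{\varphi_1},\qquad \tilde u=A^2u-2\lambda_1A .
\end{equation}
In both cases $\tilde u$ is a smooth solution, and $T$ maps solutions of the Lax pair for $u$ to solutions for $\tilde u$. The coefficients are determined by $T(\lambda_1)\varphi=0$. The zeros of $\det T$ are $\pm\lambda_1,\pm\bar\lambda_1$, and they are simple. The adjugate of $T$ is $T(\bar\lambda)^\dagger$, which has the same form as $T$ up to a sign. So the inverse of a step is a step of the same kind. We call a solution obtained from an elliptic wave by finitely many steps an \emph{elliptic localized solution}.

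By an \emph{$R$-matrix} of a solution $u$ we mean a traceless matrix $\cL(\xi,t;\lambda)$, rational in $\lambda$, such that
\begin{equation}\label{Rmat}
\begin{gathered}
\cL=\Phi\,\cL(0,0;\lambda)\,\Phi^{-1},\qquad \cL^2=R(\zeta)I,\qquad \cL=\lambda^4\sigma_3+O(\lambda^3)\quad(\lambda\to\infty),\\
\cL(-\lambda)=\sigma_3\cL(\lambda)\sigma_3,\qquad \cL(\bar\lambda)=\cL(\lambda)^\dagger .
\end{gathered}
\end{equation}
It has no real poles, since it is Hermitian with square $R$ for real $\lambda$. Near $\lambda=\infty$ the slope $\cL_{21}/(\sqrt R+\cL_{11})$ is analytic and solves \eqref{Ric}, so it equals $\sum r_j\lambda^{-j}$. The other eigenvector follows by symmetry. Hence \emph{$u$ has at most one $R$-matrix}.

\begin{prop}\label{prop:class}
Let $\cL$ be an $R$-matrix of $u$.
\begin{itemize}
\item[(i)] If $\cL$ has no poles, then $u$ is a standing wave and $\cL=L$. If $\cL$ is given only at $t=0$, then $u(\cdot,0)$ solves \eqref{ODE} with $\alpha=-\cL_{11}|_{\lambda=0}$.
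\item[(ii)] In general, $u$ is obtained from a standing wave with polynomial $R$ by Darboux steps. At most $p$ steps are needed for each set $\{\pm\lambda_1,\pm\bar\lambda_1\}$ of poles of order $p$.
\end{itemize}
\end{prop}
\begin{proof}
(i) Write $\cL_{11}=\zeta^2+A_1\zeta-\alpha$ and $\cL_{12}=\lambda(B_1\zeta+B_0)$. Here $\alpha$ is constant because $U=V=0$ at $\lambda=0$. The equation $\cL_{12,\xi}=-4\ii\zeta\cL_{12}-4\ii\lambda u\cL_{11}$ gives
\[
B_1=-u,\qquad B_0=-\tfrac\ii4u_\xi-A_1u,\qquad B_{0,\xi}=4\ii\alpha u .
\]
The coefficient of $\zeta^3$ in $\cL^2$ gives $A_1=\frac c4-\frac\nu2$. These are \eqref{L} and \eqref{ODE}.

(ii) The leading Laurent coefficient at a pole $\lambda_1$ of order $p$ is nilpotent, and its kernel is spanned by a solution $\varphi$. For imaginary $\lambda$, $\cL_{11}$ is real and $\cL_{21}=-\overline{\cL_{12}}$. So $|\varphi_1|=|\varphi_2|$ if $\lambda_1$ is imaginary. Thus $\varphi$ defines a step $T$, and $T\cL T^{-1}$ is an $R$-matrix of $\tilde u$.

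Put $z=\lambda-\lambda_1$ and use a basis whose first vector is $\varphi$. Then $T=G\operatorname{diag}(z,1)$ with $G$ holomorphic and invertible at $z=0$, and
\[
z^p\cL=\begin{pmatrix}c_1&c_2\\c_3&-c_1\end{pmatrix},\qquad c_1=O(z),\qquad c_2|_{z=0}\ne0 .
\]
The identity $c_1^2+c_2c_3=z^{2p}R$ forces $c_3=O(z^2)$. Conjugation by $\operatorname{diag}(z,1)$ therefore lowers the order of the pole. By symmetry the same happens at $-\lambda_1$ and $\pm\bar\lambda_1$, and no other pole is affected. We iterate, apply (i), and invert the steps.
\end{proof}

\section{The elliptic solutions and their Lax spectrum}
From now on $w$ is an \emph{elliptic wave}, that is, a standing wave whose polynomial $R$ has four simple roots. It is \emph{stable} if the roots are real (Type 2 in \cite{LT}) and \emph{unstable} otherwise (Types 1 and 3).

\subsection{The family of shifted backgrounds}
The quadratic polynomial $q_\nu=(R-l_\nu^2)/\zeta$ depends only on $R,\alpha,\nu$. By \eqref{L}, along the wave we have
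\begin{equation}\label{q}
q_\nu(\zeta)=|\zeta w+w^\sharp|^2\quad(\zeta\in\R),\qquad \nu_\xi=8\Im(\bar ww^\sharp),\qquad \nu_\xi^2=-16\operatorname{disc}q_\nu=-\nu^4+\cdots .
\end{equation}
So $\nu$ is nonconstant and periodic. Indeed, otherwise a limit of translates of $w$ would be zero or a plane wave, and for these $R$ has a multiple root. Thus $w(\xi+\ell,t)=e^{\ii\vartheta}w(\xi,t)$ for some $\ell>0$ and $\vartheta\in\R$. The family of shifted backgrounds
\[
\T=\{e^{\ii\gamma}w(\cdot+\xi_0,\cdot):\ \gamma,\xi_0\in\R\}
\]
is compact and invariant under translations in $\xi$ and $t$.

Let $\Sigma_-=\{\zeta<0:R(\zeta)>0\}$. On this set $L_{11}^2\ge R>0$. Hence the sign of $L_{11}(\xi,t;\zeta)$ is the same for all $(\xi,t)$ and all members of $\T$.

\begin{lemma}\label{lem:torus}
A standing wave $w'$ with the same polynomial $R$ as $w$, and with the same sign of $L_{11}$ at every point of $\Sigma_-$, belongs to $\T$.
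\end{lemma}
\begin{proof}
The polynomial determines $c$ and $\alpha^2$. If $\alpha\neq0$, the sign of $L_{11}$ at small negative $\zeta$ determines $\alpha$. Let $I$ be the set of real $\nu$ such that $|l_\nu|\le\sqrt R$ on $(0,\infty)$ and $\pm l_\nu\ge\sqrt R$ on $\Sigma_-$, with the prescribed signs. Since $l_\nu$ is affine in $\nu$, the set $I$ is an interval. It contains the ranges of $|w|^2$ and $|w'|^2$. For $\nu\in I$ we have $q_\nu\ge0$ on $\R$, so $\operatorname{disc}q_\nu\le0$.

The endpoints of the range of $|w|^2$ are turning points of a nonconstant solution of the last equation in \eqref{q}. They are therefore simple zeros of $\operatorname{disc}q_\nu$, and $I$ equals that range. Hence $(\nu,\nu_\xi)$ for $w'$ at the origin equals $(\nu,\nu_\xi)$ for $w$ at some point. By \eqref{q}, the pairs $(w,w^\sharp)$ at these points agree up to a phase. Uniqueness for \eqref{ODE} finishes the proof.
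\end{proof}

\subsection{The Floquet solutions}
Let $\Gamma$ be the Riemann surface of $y^2=R(\lambda^2)$, without its points at infinity. It is connected. For $P=(\lambda,y)$ we write $\hat P=(\lambda,-y)$. The eigenline $\ker(L-y)$ is holomorphic on $\Gamma$ and invariant under \eqref{Lax}. Let $\phi(\xi,t;P)\ne0$ be a solution which spans it and is locally holomorphic in $P$. Then
\[
\phi(\xi+\ell,0)=e^{-\ii k\ell}e^{\ii\vartheta\sigma_3/2}\phi(\xi,0),\qquad
\phi(\xi,t)=e^{-8\ii yt}e^{-8\ii\alpha t\sigma_3}\phi(\xi,0),
\]
with a locally holomorphic function $k(P)$. Hence, uniformly in $(\xi,t)$ and locally uniformly in $P$,
\begin{equation}\label{theta}
|\phi(\xi,t;P)|\asymp e^{\Im\theta}|\phi(0,0;P)|,\qquad \theta=k\xi+8yt .
\end{equation}
The function $\Im k$ is single-valued and common to all members of $\T$. It is even in $\lambda$, it changes sign under $P\mapsto\hat P$, and it is invariant under $(\lambda,y)\mapsto(\bar\lambda,-\bar y)$.

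First-order perturbation of the Floquet multiplier gives $-\ii\ell k_\lambda=\frac1{2y}\int_0^\ell\operatorname{tr}(LU_\lambda)\,d\xi$. By \eqref{L}, this means
\begin{equation}\label{dk}
dk=\frac{N(\zeta)}{y}\,d\zeta,\qquad N(\zeta)=2\zeta^2+\tfrac c2\zeta+N_0,\qquad N_0\in\R .
\end{equation}
The \emph{spectrum} is $\Sigma=\{\zeta:\Im k=0\}$. It contains the roots of $R$, and it contains $[0,\infty)$, where $|\phi|$ is constant. It also contains $\Sigma_-$. Indeed, there $\sigma_1\bar\phi$ is an eigenvector of $L$ with eigenvalue $-y$, so the constant $[\phi,\sigma_1\bar\phi]=|\phi_1|^2-|\phi_2|^2$ is not zero. By \eqref{dk}, for large $\zeta$ with $y\sim\zeta^2$, the sign of $\Im k$ is that of $\Im\zeta$.

\begin{prop}\label{prop:spec}
{\rm(i)} If $w$ is stable, with roots $E_1<E_2<E_3<E_4\le0$, then
\[
\Sigma=(-\infty,E_1]\cup[E_2,E_3]\cup[E_4,\infty).
\]
{\rm(ii)} If $w$ is unstable, there is an open set $\mathcal D\Subset\Gamma$, on whose closure $\Im y<0$ and $\lambda\neq0$, which $k$ maps conformally onto a disc with real center.
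\end{prop}
\begin{proof}
(i) Take $y\sim\zeta^2$ in the upper half-plane. On each of the two gaps $dk$ is imaginary, and $\Im k$ vanishes at both ends. So $N$ has exactly one zero in each gap, and $N/y>0$ on the three bands. It follows that $\Im k$ first increases and then decreases along each gap. By the minimum principle $\Im k>0$ in the upper half-plane. The lower half-plane follows by symmetry.

(ii) Near a nonreal root, the harmonic function $\Im k$ vanishes on an analytic arc. Suppose that $y$ is real on this arc. Then $R$ and $dk/dy=2N/R'$ are real on it. Thus the polynomials
\[
\frac{R(\zeta)-R(\eta)}{\zeta-\eta},\qquad N(\zeta)R'(\eta)-N(\eta)R'(\zeta)
\]
have infinitely many common zeros $(\zeta,\bar\zeta)$, and hence a common factor. But their top-degree parts, $(\zeta+\eta)(\zeta^2+\eta^2)$ and $8\zeta^2\eta^2(\eta-\zeta)$, are coprime. So the arc contains a point with $\Im y\neq0$ and $dk\ne0$. Changing the sheet if necessary, we get $\Im y<0$.
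\end{proof}

\section{The Jost solutions}
In this section the background may be stable or unstable. We call smooth data $u_0$ \emph{localized} if there are $w_\pm\in\T$ such that $u_0-w_\pm(\cdot,0)$ and all its derivatives decay faster than any power as $\xi\to\pm\infty$. We call them \emph{exponentially localized} if in addition $u_0-w_\pm(\cdot,0)=O(e^{-\delta|\xi|})$ for some $\delta>0$. Different shifts at the two ends are allowed, as in the exact solutions of \cite{LT}. By Lemma \ref{lem:LWP}, localized data generate a solution $u$ which stays localized on its interval of existence. We denote the objects attached to $w_\pm$ by $L_\pm$ and $\phi_\pm$.

\begin{lemma}\label{lem:Jost}
For $\mp\Im k(P)\ge0$ there are nonzero solutions $\psi_\pm(\xi,t;P)$ of \eqref{Lax} such that, for each $t$,
\[
\psi_\pm=\phi_\pm+o(|\phi_\pm|)\qquad(\xi\to\pm\infty).
\]
They are continuous in $P$, holomorphic where $\Im k\neq0$, and have the same symmetries as $\phi_\pm$. For exponentially localized data they are holomorphic for $\mp\Im k>-\delta/2$. If $u_0=w_\pm(\cdot,0)$ near $\pm\infty$, they are holomorphic on all of $\Gamma$.
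\end{lemma}
\begin{proof}
Let $Y(\xi,\xi')$ be the spatial propagator of $w_+$ at $t=0$. The Cayley--Hamilton formula for powers of the monodromy matrix gives $\|Y\|\le C(1+|\xi-\xi'|)e^{|\Im k||\xi-\xi'|}$, locally uniformly in $P$. Consider
\begin{equation}\label{Volt}
\psi_+(\xi)=\phi_+(\xi)-\int_\xi^\infty Y(\xi,\xi')\big(U[u_0]-U[w_+]\big)(\xi')\,\psi_+(\xi')\,d\xi' .
\end{equation}
For the unknown $e^{\ii k\xi}\psi_+$ on $\xi\ge0$, the kernel is at most $C(1+\xi')e^{(|\Im k|+\Im k)\xi'}|u_0-w_+|(\xi')$. Iteration proves all the claims at $t=0$. We extend $\psi_+$ in time by \eqref{Lax}. The propagators from $(\xi,0)$ to $(\xi,t)$ for $u$ and $w_+$ are bounded in $\xi$, and their difference tends to zero as $\xi\to+\infty$. So the asymptotic condition persists. The proof for $\psi_-$ is the same.
\end{proof}

\begin{lemma}\label{lem:large}
Fix $(\xi,t)$, and let $\lambda\to\infty$ with $y\sim\lambda^4$ and $\mp\Im k\ge0$. Then $|\psi_\pm(\xi,t)|\asymp e^{\Im\theta}|\phi_\pm(0,0)|$, and the slope of $\psi_\pm$ has the asymptotic expansion $\sum r_j\lambda^{-j}$.
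\end{lemma}
\begin{proof}
Fix $n$, and let $r^{(n)}[u]=\sum_{j\le n+2}r_j[u]\lambda^{-j}$. The slopes $r_\pm$ of $\phi_\pm$ are the sums of the convergent series $\sum r_j[w_\pm]\lambda^{-j}$. Take a smooth partition of unity $\chi_\pm(\xi)$ with $\chi_\pm=1$ near $\pm\infty$, and put
\[
r=r^{(n)}[u]+\sum_\pm\chi_\pm\big(r_\pm-r^{(n)}[w_\pm]\big),\qquad s(\lambda)=-\overline{r(\bar\lambda)} .
\]
The error made by $r$ in \eqref{Ric} is analytic for $|\lambda|\ge\lambda_0$ and is $O(\lambda^{-n})$. On $|\lambda|=\lambda_0$ it is bounded by an integrable function of $\xi$, since $r_\pm$ are exact solutions for $w_\pm$. By the Schwarz lemma its $L^1$ norm is $O(\lambda^{-n})$. The substitution $\psi=\left(\begin{smallmatrix}1&s\\r&1\end{smallmatrix}\right)F$ therefore gives
\[
F_\xi=\big(\operatorname{diag}(d_1,d_2)+\mathcal E\big)F,\qquad d_1=-2\ii\zeta+2\ii\lambda ur,\qquad d_2=2\ii\zeta+2\ii\lambda\bar us,
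\]
with $\|\mathcal E\|_{L^1}=O(\lambda^{-n})$.

On each half-line, $d_{1,2}$ differ from their background values by functions whose $L^1$ norms are bounded uniformly in $\lambda$. The background values are periodic and equal $\mp2\ii\zeta+O(1)$, and their real parts have means $\pm\Im k$. Hence
\[
\Re\int_{\xi'}^\xi d_{1,2}=\pm(\xi-\xi')\Im k+O(1),
\]
and \eqref{theta} is uniform for large $\lambda$. The Volterra equation for $F\exp(-\int_0^\xi d_1)$, integrated from the relevant infinity, thus has a kernel bounded by $C\|\mathcal E\|$. Its solution is $(1,0)^T+O(\lambda^{-n})$. The corresponding $\psi$ is asymptotic to a multiple of $\phi_\pm/|\phi_\pm(0,t)|$ by a constant of modulus $\asymp1$. Since $n$ is arbitrary, both claims follow.
\end{proof}

The case $y\sim-\lambda^4$ follows from the symmetry $\psi\mapsto\sigma_2\bar\psi$. For $\Im k(P)\ge0$ we define
\begin{equation}\label{S}
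\begin{gathered}
S(\xi,t;P)=\frac{\psi_-(P)\circ\psi_+(\hat P)}{[\psi_-(P),\psi_+(\hat P)]},\qquad
\Delta(P)=\frac{|[\psi_-(P),\psi_+(\hat P)]|}{|\phi_-(0,0;P)|\,|\phi_+(0,0;\hat P)|},\\
M_-=e^{-\Im\theta(P)}\frac{|\psi_-(\xi,t;P)|}{|\phi_-(0,0;P)|},\qquad
M_+=e^{\Im\theta(P)}\frac{|\psi_+(\xi,t;\hat P)|}{|\phi_+(0,0;\hat P)|}.
\end{gathered}
\end{equation}
These quantities do not depend on the normalization of $\phi_\pm$, and $\Delta$ does not depend on $(\xi,t)$. We have
\begin{equation}\label{Sbound}
S^2=I,\qquad S=\Phi S(0,0)\Phi^{-1},\qquad \|S\|\le2M_-M_+/\Delta .
\end{equation}
By Lemma \ref{lem:large}, for fixed $(\xi,t)$ and $\lambda\to\infty$,
\begin{equation}\label{Sinf}
\Delta\asymp1,\qquad M_\pm\asymp1,\qquad yS=\lambda^4\sigma_3+O(\lambda^3).
\end{equation}
Moreover, for $y\sim\lambda^4$ the matrix $S$ has a full expansion in $1/\lambda$, and $S_{21}/(1+S_{11})\sim\sum r_j\lambda^{-j}$.

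Where all four Jost solutions exist and $y\neq0$, we write
\[
f=\psi_-(P),\quad \hat f=\psi_-(\hat P),\quad g=\psi_+(P),\quad \hat g=\psi_+(\hat P),\qquad f=ag+b\hat g,\quad \hat f=\hat a\hat g+\hat bg .
\]
The scattering coefficients $a,b,\hat a,\hat b$ do not depend on $(\xi,t)$, and
\begin{equation}\label{split}
S(P)=\frac{g\circ\hat g}{[g,\hat g]}+\frac ba\,\frac{\hat g\circ\hat g}{[g,\hat g]},\qquad
-S(\hat P)=\frac{g\circ\hat g}{[g,\hat g]}+\frac{\hat b}{\hat a}\,\frac{g\circ g}{[g,\hat g]}.
\end{equation}
There are analogous formulas with $f,\hat f$ in place of $\hat g,g$. For large real $\zeta$ the slopes of $f$ and $g$ have the same expansion. So if $|\phi_\pm(0,0)|\asymp1$, then $|a|,|\hat a|\asymp1$, and $b,\hat b$ decay faster than any power of $\zeta$.

\section{Global solutions on the stable backgrounds}
In this section and the next, $w$ is stable and $u_0$ is exponentially localized. All constants $C$ are independent of $(\xi,t)$.

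We identify $\Omega=\C\setminus\Sigma$ with the set of $P$ such that $\Im\lambda>0$ and $\Im k>0$. For $\zeta\in\Sigma$, the letter $P$ denotes the boundary value from above. The boundary value from below is $\hat P$, up to the sign of $\lambda$. This sign does not affect the vector
\[
\check S=(S_{11},\lambda S_{12},\lambda S_{21}).
\]
By the symmetries, $M_\pm$ and $\Delta$ are continuous functions of $\zeta\in\C$, invariant under conjugation. Since $|\psi_\pm|$ is constant for real $\lambda$,
\begin{equation}\label{M1}
M_\pm=1\quad\text{on }[0,\infty).
\end{equation}

The Wronskian in \eqref{S} continues holomorphically across the boundary of $\Omega$. By \eqref{Sinf}, $\Delta$ therefore has finitely many zeros, each of finite order. The zeros in $\Omega$ are the \emph{eigenvalues}. Zeros on $[0,\infty)$, the spectral singularities, are allowed.

On $\Sigma_-$ we normalize $\phi_\pm(\hat P)=\sigma_1\overline{\phi_\pm(P)}$ and $|\phi_\pm(0,0)|^2=|L_{\pm,11}(0,0)/y|\ge1$. The $(1,1)$ entry of the identity $L/y=\phi(P)\circ\phi(\hat P)/[\phi(P),\phi(\hat P)]$ then gives
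\[
[f,\hat f]=[g,\hat g]=\varepsilon:=\operatorname{sign}(L_{11}/y).
\]
Hence $\hat a=\bar a$, $\hat b=\bar b$ and $|a|^2-|b|^2=1$. On $\Sigma$ put $D=S(P)-S(\hat P)$ and $K=S(P)+S(\hat P)$. Expanding $f\circ\hat f$ and using \eqref{split}, we find $D=\varepsilon|a|^{-2}(f\circ\hat f+g\circ\hat g)$ on $\Sigma_-$. Therefore, on $\Sigma_-$,
\begin{equation}\label{pos}
\varepsilon D_{11}=\frac{|f|^2+|g|^2}{|a|^2}\ge\frac{M_\pm^2}{|a|^2},\qquad
\|D\|\le2\varepsilon D_{11},\qquad \|K\|\le4|ab|\,\varepsilon D_{11}.
\end{equation}
On the same set,
\begin{equation}\label{Da}
\Delta=|ay|\,\big|L_{-,11}(0,0)L_{+,11}(0,0)\big|^{-1/2}.
\end{equation}
Thus $|ay|\le C(1+\zeta^2)$. Since $|a|\ge1$, the function $\Delta$ has no zeros on $\Sigma_-$. At a negative root $E_j$ it vanishes at most to first order in the local parameter, so $\Delta\ge|y|/C$ near $E_j$.

We fix a real polynomial $h$ with the following properties:
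\begin{itemize}
\item[-] $h/\Delta$ is bounded near every point of $\Omega\cup[0,\infty)$;
\item[-] $h\neq0$ on $\Sigma\cap(-\infty,0)$, and $h$ has the sign $\varepsilon$ on $\Sigma_-$.
\end{itemize}
The first is achieved by zeros of high even order, and the second by linear factors vanishing in the gaps. We also fix an integer $n\ge\deg h+1$ and set
\[
X(\xi,t)=\int_{\Sigma_-}\frac{hD_{11}}{(1+\zeta^2)^n}\,d\zeta .
\]
The integrand is positive. The integral is finite for each $(\xi,t)$ by \eqref{Sbound} and \eqref{Sinf}.

\begin{prop}\label{prop:apriori}
On the whole interval of existence, $X\le C$. Moreover:
\begin{itemize}
\item[(i)] $M_\pm\le C$ on each compact subset of $\Omega$;
\item[(ii)] $M_\pm^2\le C/|\Im\zeta|$ near each point of $\Sigma_-\cup(0,\infty)$;
\item[(iii)] $|h\check S|\le C/|\Im\zeta|$ on each bounded set.
\end{itemize}
\end{prop}
\begin{proof}
We first estimate $M_\pm$ by $X$. Let $d=(\lambda+\ii)^4$ if $\alpha\neq0$, and $d=\lambda(\lambda+\ii)^3$ if $\alpha=0$. Since the roots of $R$ are simple, the norm of $Z=(L_-(0,0)+y)/d$ is bounded above and below on $\Omega$. Locally $Z=\phi_-(0,0)\,e$ with a holomorphic row vector $e$, so $M_-\|Z\|=\|e^{\ii\theta}\psi_-e\|$. Hence $\ln(M_-\|Z\|)$ is subharmonic in $\Omega$. By \eqref{Sinf} it is bounded for each fixed $(\xi,t)$. The same argument applies to $M_+$.

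Let $\omega_\zeta$ be the harmonic measure of $\Omega$. The maximum principle and \eqref{M1} give
\[
\ln M_\pm^2(\zeta)\le C+\int_{\Sigma_-}\ln M_\pm^2\,d\omega_\zeta .
\]
By \eqref{pos} we have $M_\pm^2\le\varrho G$ on $\Sigma_-$, where
\[
G=\frac{|y|\,hD_{11}}{(1+\zeta^2)^n},\qquad \varrho=\frac{|a|^2(1+\zeta^2)^n}{|hy|}.
\]
The function $\varrho$ is positive, continuous and independent of $(\xi,t)$. By \eqref{Da} and \eqref{harm}, $\ln\varrho$ is integrable with respect to $\omega_\zeta$. Jensen's inequality for the normalized restriction of $\omega_\zeta$ to $\Sigma_-$ yields
\begin{equation}\label{key}
M_\pm^2(\zeta)\le C\exp\Big(\int_{\Sigma_-}\ln\varrho\,d\omega_\zeta\Big)\Big(1+\int_{\Sigma_-}G\,d\omega_\zeta\Big)^{\omega_\zeta(\Sigma_-)}.
\end{equation}
On a compact subset of $\Omega$ we have $\int G\,d\omega_\zeta\le CX$ by \eqref{harm}. We also have $\omega_\zeta(\Sigma_-)\le\kappa$ for some $\kappa<1$, because $[0,\infty)$ has positive harmonic measure. Thus
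\begin{equation}\label{MX}
M_\pm^2\le C(1+X)^\kappa\quad\text{on that subset}.
\end{equation}

Next we estimate $X$ by $M_\pm$. The function $hS_{11}/(1+\zeta^2)^n$ has no poles in $\Omega$ other than $\pm\ii$. It is $O(\zeta^{-2})$ at infinity and $O(|\zeta-E_j|^{-1/2})$ at the roots, and it is bounded near the rest of $\Sigma$. By the residue theorem,
\[
X+\int_0^\infty\frac{hD_{11}}{(1+\zeta^2)^n}\,d\zeta=\sum_\pm\oint_{|\zeta\mp\ii|=1/2}\frac{hS_{11}}{(1+\zeta^2)^n}\,d\zeta .
\]
The integral over $(0,\infty)$ is bounded by \eqref{Sbound} and \eqref{M1}. The right side is at most $C(1+X)^\kappa$ by \eqref{Sbound} and \eqref{MX}. Therefore
\[
X\le C+C(1+X)^\kappa .
\]
As $X$ is finite and $\kappa<1$, we get $X\le C$, and (i) follows.

The function $\int G\,d\omega_\zeta$ is positive and harmonic in both half-planes, and it is bounded at $\pm\ii$. By Harnack's inequality it is at most $C/|\Im\zeta|$ on bounded sets. The exponential factor in \eqref{key} is bounded near each point of $\Sigma_-\cup(0,\infty)$. This proves (ii).

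Finally, $h\check S/(1+\zeta^2)^{n+1}$ is the sum of its principal parts at $\pm\ii$ and the Cauchy integral of its jump across $\Sigma$. The principal parts have bounded coefficients by (i). The jump has bounded $L^1$ norm by \eqref{M1}, \eqref{pos} and $X\le C$. Together with (i), this proves (iii).
\end{proof}

\begin{theorem}[Global existence]\label{thm:global}
Let $w$ be stable and let $u_0$ be exponentially localized. Then the solution $u$ exists for all $t\in\R$, and $u$ and each of its derivatives are bounded on $\R^2$.
\end{theorem}
\begin{proof}
The function $H=hy^3\check S$ is holomorphic in $\Omega$ and bounded on bounded sets. It is $O(|\zeta|^{p})$ at infinity, with $p$ independent of $(\xi,t)$. Since $y$ changes sign across $\Sigma$, the jump of $H$ is $J=hy^3(K_{11},\lambda K_{12},\lambda K_{21})$. We claim that
\begin{equation}\label{mom}
\int_\Sigma(1+|\zeta|)^j|J|\,d\zeta\le C_j\qquad\text{for all }j .
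\end{equation}
On $\Sigma_-$ this follows from \eqref{pos} and $X\le C$, because $|ab||y|^3$ is bounded and rapidly decreasing. On bounded parts of $(0,\infty)$ we have $\|hK\|\le4|h|/\Delta\le C$. For large positive $\zeta$, \eqref{split} and \eqref{M1} give $\|K\|\le C(|b|+|\hat b|)$. This proves \eqref{mom}.

The difference between $H$ and the Cauchy integral of $J$ is entire, and it has polynomial growth by Lemma \ref{lem:mean}. Hence
\begin{equation}\label{H}
H(\zeta)=H_0(\zeta)+\frac1{2\pi\ii}\int_\Sigma\frac{J(s)\,ds}{s-\zeta},
\end{equation}
where $H_0$ is a polynomial of degree at most $p$. By Proposition \ref{prop:apriori}(i) and \eqref{mom}, $|H_0|\le C$ on $|\zeta-\ii|=\frac12$. So the coefficients of $H_0$ are bounded.

It follows that every coefficient of the expansion of $H$ as $\zeta\to+\ii\infty$ is bounded in $(\xi,t)$, and that the expansion is uniform. The same is then true of $S$ and of $S_{21}/(1+S_{11})\sim\sum r_j\lambda^{-j}$. By \eqref{rj}, all $\xi$-derivatives of $u$ are bounded, and the equation bounds the $t$-derivatives. Lemma \ref{lem:LWP} shows that $u$ is global.
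\end{proof}

\section{Asymptotic analysis on the stable backgrounds}
We now determine the limits of the translates $u^{\xi,t}=u(\xi+\cdot,t+\cdot)$. Distances are taken in a fixed metric for the topology of $C^\infty_{\rm loc}(\R^2)$.

Let $\zeta_1,\dots,\zeta_m$ be the eigenvalues with $\Im\zeta_j\ge0$, and let $n_j$ be their orders as zeros of the Wronskian. Define
\begin{equation}\label{vj}
\beta_j=2\Im k(\zeta_j)>0,\qquad v_j=-\frac{16\Im y(\zeta_j)}{\beta_j},
\end{equation}
so that $2\Im\theta(\zeta_j)=\beta_j(\xi-v_jt)$. The corresponding windows are
\[
W_j(t,\rho)=\big\{\xi:\ \beta_j|\xi-v_jt|\le(n_j-1)\ln|t|+\rho\big\}.
\]
For $v\in\R$, let $\mathbb B_v$ be the set of solutions obtained from an elliptic wave with polynomial $R$ by at most $n_j$ Darboux steps at $\sqrt{\zeta_j}$, for each $j$ with $v_j=v$.

\begin{lemma}\label{lem:pole}
Let $f,\hat g$ be nonzero solutions of \eqref{Lax}, holomorphic in a disc about $\zeta_j$. Suppose that $[f,\hat g]$ vanishes at $\zeta_j$ to order at most $n_j$, and that $e^{\ii\theta}f$ and $e^{-\ii\theta}\hat g$ are bounded on the disc uniformly in $(\xi,t)$. Then the coefficients of the principal part of $f\circ\hat g/[f,\hat g]$ at $\zeta_j$ are at most
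\begin{equation}\label{pp}
C(1+|\xi|+|t|)^{n_j-1}e^{-\beta_j|\xi-v_jt|}.
\end{equation}
\end{lemma}
\begin{proof}
Complete $\hat g$ to a holomorphic basis $e,\hat g$ of solutions and write $f=c_1e+c_2\hat g$. The functions $c_1,c_2$ depend only on $\zeta$, and
\[
\frac{f\circ\hat g}{[f,\hat g]}=\frac{e\circ\hat g}{[e,\hat g]}+\frac{c_2\,e^{2\ii\theta}}{[f,\hat g]}\,(e^{-\ii\theta}\hat g)\circ(e^{-\ii\theta}\hat g).
\]
The first term is holomorphic. The principal part of the second involves at most $n_j-1$ derivatives of $e^{2\ii\theta}$. This gives \eqref{pp} for $\xi\ge v_jt$. For $\xi\le v_jt$ we exchange the roles of $f$ and $\hat g$.
\end{proof}

\begin{theorem}[Soliton resolution]\label{thm:res}
Let $w$ be stable and let $u_0$ be exponentially localized.
\begin{itemize}
\item[(i)] Outside the windows, the solution approaches the shifted backgrounds:
\[
\lim_{\rho\to\infty}\ \limsup_{|t|\to\infty}\ \sup_{\xi\notin\bigcup_jW_j(t,\rho)}\dist(u^{\xi,t},\T)=0 .
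\]
\item[(ii)] If $v\in\R$, and $\eta>0$ is smaller than every nonzero $|v-v_j|$, then
\[
\lim_{|t|\to\infty}\ \sup_{|\xi-vt|\le\eta|t|}\dist(u^{\xi,t},\mathbb B_v)=0 .
\]
\item[(iii)] If $n_j=1$, then $\liminf_{|t|\to\infty}\dist(u^{v_jt,t},\T)>0$.
\end{itemize}
\end{theorem}
\begin{proof}
Take any sequence $(\xi_i,t_i)$ with $|t_i|\to\infty$, and put $\tau_i=|\xi_i|+|t_i|$. By Theorem \ref{thm:global} and Proposition \ref{prop:apriori}, we may pass to a subsequence such that $u^{\xi_i,t_i}\to u_\infty$ in $C^\infty_{\rm loc}$, and $S_i=S(\xi_i,t_i;\cdot)\to S_\infty$ locally uniformly in $\Omega$ away from the eigenvalues. We may also assume that $(\xi_i,t_i)/\tau_i\to(\xi_*,t_*)\neq(0,0)$. We shall show that $\cL=yS_\infty$ gives an $R$-matrix of $u_\infty$.

\emph{Step 1: continuation across the spectrum.} Let $\theta_i=k\xi_i+8yt_i$. By \eqref{dk}, the $\zeta$-derivative of $\theta_i/\tau_i$ tends to
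\[
\Theta=\frac{\xi_*N+4t_*R'}{y},
\]
which has at most three zeros. Let $\zeta_0\in\Sigma_-\cup(0,\infty)$ satisfy $\Theta(\zeta_0)\neq0$ and $\Delta(\zeta_0)\ne0$. Continue $P(\zeta)$ from the upper half-plane to a small disc $\mathcal B$ about $\zeta_0$. The four Jost solutions are holomorphic on $\mathcal B$, and $a,\hat a\ne0$ there. We evaluate them at $(\xi_i,t_i)$.

Suppose that $\Theta(\zeta_0)>0$. Since $\theta_i$ is real on $\mathcal B\cap\R$, we have $\Im\theta_i/\Im\zeta\ge\tau_i/C$ on $\mathcal B$ for large $i$. By Proposition \ref{prop:apriori}(ii), $|\hat g|^2$ on the upper half of $\mathcal B$ and $|g|^2$ on the lower half are at most
\[
C|\Im\zeta|^{-1}e^{-\tau_i|\Im\zeta|/C}.
\]
Consider the matrix $S_i^\flat=g\circ\hat g/[g,\hat g]$, which is holomorphic on all of $\mathcal B$. By \eqref{split}, the same bound holds for $S_i^\flat-S_i(P)$ on the upper half and for $S_i^\flat+S_i(\hat P)$ on the lower half. In particular $\|S_i^\flat\|\le C/|\Im\zeta|$ on $\mathcal B$. By Lemma \ref{lem:mean} and Vitali's theorem, $S_i^\flat$ converges in $\mathcal B$ to a holomorphic matrix $S^\flat$. The product $y(P)S^\flat$ agrees with $yS_\infty$ on both halves, with $\lambda$ continued through $\mathcal B$.

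If $\Theta(\zeta_0)<0$, then $f$ is small on the upper half and $\hat f$ on the lower half. The same argument then applies with $S_i^\flat=f\circ\hat f/[f,\hat f]$.

For real $\zeta>0$ the vectors $g,\hat g$ are orthogonal. On $\Sigma_-$, in the normalization of Section 5, $\hat g=\sigma_1\bar g$ and $[g,\hat g]=\varepsilon$. The same holds for $f,\hat f$. So in both cases
\begin{equation}\label{flat}
S^\flat\text{ is Hermitian for }\zeta>0,\qquad \|S^\flat\|\le2\varepsilon S^\flat_{11}\text{ on }\Sigma_- .
\end{equation}

\emph{Step 2: the remaining points of the spectrum.} By Step 1, $y\check S_\infty$ is holomorphic on $\C$ outside the eigenvalues and a finite subset of $\Sigma$. Let $\zeta_0$ belong to this subset. We combine Proposition \ref{prop:apriori}(iii) with Lemma \ref{lem:mean}, applied to discs centered at $\zeta$ with radius $|\zeta-\zeta_0|/2$. This shows that $\zeta_0$ is at worst a pole. There are three cases.
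\begin{itemize}
\item[-] $\zeta_0\ge0$. By \eqref{flat}, $\cL$ is Hermitian with square $R$ for real $\lambda$. It is therefore locally bounded on the real axis and has no pole at $\lambda=\sqrt{\zeta_0}$.
\item[-] $\zeta_0\in\Sigma_-$. Here $h(\zeta_0)\neq0$, so the pole is at most simple. By \eqref{flat}, $\varepsilon S^\flat_{11}$ is positive on both sides of $\zeta_0$, so it has no pole. By \eqref{flat} again, the other entries have none.
\item[-] $\zeta_0=E_j<0$. Here $h(\zeta_0)\ne0$ and $|y|\asymp|\zeta-E_j|^{1/2}$. Thus $\|\cL\|\le C|\zeta-E_j|^{-1/2}$, and the singularity is removable.
\end{itemize}

\emph{Step 3: the point at infinity.} By \eqref{H}, the entire function $hy^3\check S_\infty$ is bounded by $C(1+|\zeta|)^p+C/|\Im\zeta|$. By Lemma \ref{lem:mean} it is a polynomial. So $\cL$ is rational in $\lambda$ and satisfies $\cL(-\lambda)=\sigma_3\cL(\lambda)\sigma_3$. The other symmetry in \eqref{Rmat} follows from \eqref{flat}. The expansion of $S$ at $+\ii\infty$ is uniform in $(\xi,t)$, so $\cL=\lambda^4\sigma_3+O(\lambda^3)$.

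For fixed $(\xi,t)$, the matrices $yS(\xi_i+\xi,t_i+t)$ converge to $\Phi_\infty\cL\Phi_\infty^{-1}$, where $\Phi_\infty(\xi,t)$ is the fundamental matrix of $u_\infty$. The preceding argument applies to this shifted sequence as well. Hence $\Phi_\infty\cL\Phi_\infty^{-1}$ is an $R$-matrix of $u_\infty$. Its poles lie over $\zeta_j,\bar\zeta_j$ and have order at most $n_j$.

\emph{Step 4: identification of the limit.} By Proposition \ref{prop:apriori}(i), Lemma \ref{lem:pole} applies to $S$. Since $\tau_i\le C(|t_i|+|\xi_i-v_jt_i|)$, the poles over $\zeta_j$ and $\bar\zeta_j$ are absent whenever
\[
\beta_j|\xi_i-v_jt_i|-(n_j-1)\ln|t_i|\to+\infty .
\]
If this holds for all $j$, then $u_\infty$ is a standing wave by Proposition \ref{prop:class}(i). By \eqref{flat} and Lemma \ref{lem:torus}, it belongs to $\T$. If $|\xi_i-vt_i|\le\eta|t_i|$, the condition holds for all $j$ with $v_j\neq v$, and $u_\infty\in\mathbb B_v$ by Proposition \ref{prop:class}(ii). As the sequence was arbitrary, (i) and (ii) follow by contradiction.

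For (iii), let $n_j=1$ and $\xi_i=v_jt_i$. The vectors $m_-=e^{\ii\theta}f$ and $m_+=e^{-\ii\theta}\hat g$ are uniformly bounded near $\zeta_j$. At $\zeta_j$ they are parallel and have comparable lengths, because $\Im\theta(\zeta_j)=0$. The derivative of $[m_-,m_+]=[f,\hat g]$ at $\zeta_j$ is a fixed nonzero number, so these lengths are bounded below. Hence the residue of $S_\infty$ at $\zeta_j$ is not zero. By uniqueness of the $R$-matrix, $u_\infty\notin\T$.
\end{proof}

\begin{rmk}
If the eigenvalues are simple and the velocities are distinct, each window has bounded width and carries exactly one elliptic localized wave. This is the picture found in \cite{LT} for exact solutions. If there are no eigenvalues, then $\sup_\xi\dist(u^{\xi,t},\T)\to0$. The logarithmic width of the windows for $n_j>1$ is familiar from the multiple-pole solitons of the NLS equation \cite{Sch}.
\end{rmk}

\section{Asymptotic analysis on the unstable backgrounds}
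We first show that the exact solutions resolve on every background. We then show that on an unstable background this behavior is exceptional.

\subsection{The exact solutions}
\begin{theorem}\label{thm:exact}
Let $w$ be any elliptic wave, and let $\zeta_1,\dots,\zeta_m\notin\Sigma$ be distinct points of the upper half-plane. Let $u$ be obtained from $w$ by $n_j$ steps of the first kind at $\sqrt{\zeta_j}$ for each $j$. Define $\beta_j,v_j$ by \eqref{vj} on the sheet $\Im k>0$. Then conclusions {\rm(i)} and {\rm(ii)} of Theorem \ref{thm:res} hold.
\end{theorem}
\begin{proof}
In \eqref{DT1} we have $|A|=1$ and $|B|\le2|\Im\lambda_1|$. So the product $T$ of the Darboux matrices has bounded coefficients. The $R$-matrix $\cL=TLT^{-1}$ therefore has a fixed denominator and a numerator with bounded coefficients. By \eqref{rj} all derivatives of $u$ are bounded, and every limit of translates inherits an $R$-matrix.

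Near $\zeta_j$ we have $\cL=y\,f\circ\hat g/[f,\hat g]$ with $f=T\phi(P)$ and $\hat g=T\phi(\hat P)$. If $f$ or $\hat g$ vanishes at $\zeta_j$, we divide it by the appropriate power of $\zeta-\zeta_j$. Then Lemma \ref{lem:pole} applies.

For imaginary $\lambda$ we have $T^\dagger\sigma_3T=(\det T)\sigma_3$ with $\det T>0$. So $T$ preserves the sign of $|\phi_1|^2-|\phi_2|^2$, and $\cL_{11}$ has the sign of $L_{11}$ on $\Sigma_-$. Since $\cL_{11}^2\ge R$ there, this sign persists in the limit. Step 4 of the preceding proof now gives the result.
\end{proof}

\subsection{Failure of the conjecture}
Let $u$ be a smooth bounded solution on $\R\times[0,\infty)$. We call a velocity $v$ \emph{regular} if there are $w_{(t)}\in\T$ such that $u^{vt,t}-w_{(t)}\to0$ locally uniformly as $t\to+\infty$. We say that $u_0$ \emph{resolves weakly} if it is the initial value of such a solution whose regular velocities are dense in $\R$.

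This is much weaker than the conclusion of Theorems \ref{thm:global} and \ref{thm:res}. It allows countably many localized waves of any shape, and it requires no control of derivatives.

\begin{theorem}[Failure of soliton resolution]\label{thm:fail}
Let $w$ be unstable, and let $\gamma=\{P\in\mathcal D:\Im k=0\}$, with $\mathcal D$ as in Proposition \ref{prop:spec}. If localized data $u_0$ resolve weakly, then
\begin{equation}\label{refl}
[\psi_-(P),\psi_+(P)]=0\qquad\text{for all }P\in\gamma .
\end{equation}
Consequently:
\begin{itemize}
\item[(i)] if $u_0=w_\pm(\cdot,0)$ near $\pm\infty$ and $u_0$ resolves weakly, then $u_0\equiv w_-(\cdot,0)$;
\item[(ii)] there is an open dense subset of the Schwartz space, containing $C_c^\infty(\R)\setminus\{0\}$, such that $w(\cdot,0)+p$ does not resolve weakly for any $p$ in this subset.
\end{itemize}
\end{theorem}
\begin{proof}
For $P\in\mathcal D$ put $\mu_v(P)=v\Im k+8\Im y$ and $I(P)=\{v:\mu_v(P)<0\}$. The set $I(P)$ is an open interval containing $0$.

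\emph{Step 1: decaying solutions along a regular ray.} Fix a regular $v$, and let $P$ range over a closed disc in $\mathcal D$ on which $\mu_v<0$. For $\tau>0$, let $A_i$ be the propagator of \eqref{Lax} from $i\tau(v,1)$ to $(i+1)\tau(v,1)$, where $i=1,2,\dots$. Write $w_i=w_{(i\tau)}$. Let $G_i$ be the matrix with columns $\phi(0,0;P)$ and $\phi(0,0;\hat P)$ for the wave $w_i$. Since $\T$ is compact, we may choose $G_i$ holomorphic in $P$ with $G_i^{\pm1}$ uniformly bounded.

We have $w_{i+1}-w_i^{v\tau,\tau}\to0$ locally uniformly, and hence with all derivatives. By Lemma \ref{lem:prop} and \eqref{theta},
\[
G_{i+1}^{-1}A_iG_i=\operatorname{diag}(\rho_i,\rho_i')+o(1),\qquad |\rho_i|\asymp|\rho'_i|^{-1}\asymp e^{\mu_v\tau},
\]
uniformly in $P$. The constants implied by $\asymp$ do not depend on $\tau$.

Take $\tau$ large, and then $i$ large. The inverses of these matrices act on slopes by M\"obius maps which send the closed unit disc into the disc of radius $\frac12$. The nested images therefore shrink to a point, uniformly in $P$, and this point is holomorphic in $P$. We obtain a holomorphic line $\Lambda_v(P)\subset\C^2$ such that
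\[
|\psi(vt,t)|\le Ce^{(\mu_v+O(1/\tau))t}\qquad\text{if }\psi(0,0)\in\Lambda_v(P).
\]
Since the Wronskian is constant, no other solution decays along the ray. Hence $\Lambda_v(P)$ does not depend on $\tau$, and $|\psi(vt,t)|\le e^{(\mu_v+o(1))t}$.

\emph{Step 2: independence of the velocity.} We have $|\psi(v't,t)|\le e^{C|v-v'|t}|\psi(vt,t)|$. So $\Lambda_v(P)=\Lambda_{v'}(P)$ for regular $v,v'\in I(P)$ with $C|v-v'|<|\mu_v(P)|$. By density, $\Lambda(P)=\Lambda_v(P)$ is the same for all regular $v\in I(P)$. Locally in $P$ one $v$ can be used, so $\Lambda$ is holomorphic on $\mathcal D$.

\emph{Step 3: return to $t=0$.} Let $\psi(0,0)\in\Lambda(P)$. By Lemma \ref{lem:prop}, for regular $v\in I(P)$,
\[
|\psi(vt,0)|\le Ce^{Ct}|\psi(vt,t)|\le e^{(C+\mu_v+o(1))t},
\]
with $C$ independent of $v$. If $\Im k(P)<0$, we take $v$ large and positive. Then $\psi(\xi,0)\to0$ as $\xi\to+\infty$, so $\psi$ is a multiple of $\psi_+(P)$. If $\Im k(P)>0$, we take $v$ large and negative and find that $\psi$ is a multiple of $\psi_-(P)$. Letting $P$ tend to $\gamma$ from both sides, we obtain \eqref{refl}.

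\emph{Step 4: compactly supported perturbations.} In case (i) the Jost solutions are holomorphic on the connected surface $\Gamma$. So \eqref{refl} holds on all of $\Gamma$. At $t=0$ let $\cL$ be the solution of $\cL_\xi=[U,\cL]$ which equals $L_-$ near $-\infty$. It is entire in $\lambda$, and it has the square and the symmetries required in \eqref{Rmat}.

Its eigenvectors for $y$ and $-y$ are $\psi_-(P)$ and $\psi_-(\hat P)$. The latter is parallel to $\psi_+(\hat P)$. Hence $\cL=yS(P)$ for $\Im k(P)\ge0$ and $y\ne0$, and \eqref{Sinf} gives $\cL=\lambda^4\sigma_3+O(\lambda^3)$. So $\cL$ is a polynomial. By Proposition \ref{prop:class}(i), $u_0$ solves the same equation \eqref{ODE} as $w_-(\cdot,0)$. They agree on a half-line, so they coincide.

For (ii), consider the set of $p$ for which \eqref{refl} fails. It is open, because the solution of \eqref{Volt} depends continuously on $p$. By Step 4 it contains $C_c^\infty(\R)\setminus\{0\}$, which is dense.
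\end{proof}

\section{Conclusions}
For the DNLS equation, soliton resolution on an elliptic background holds for all exponentially localized data when the branch points are real. Otherwise it fails for generic data. The exact solutions resolve in both cases, so they cannot distinguish the two.

Our asymptotic results are qualitative. Unlike the formulas of \cite{LT} for exact solutions, they give no rate of convergence and no explicit shifts. On unstable backgrounds we have not proved global existence, and we have not described the state which replaces the background along the nonregular rays. The results of \cite{BM} suggest a modulated wave of higher genus.

\appendix
\section{Auxiliary results}
\subsection{The local Cauchy problem}
\begin{lemma}\label{lem:LWP}
Localized data generate a unique smooth solution on a maximal time interval such that $u-w_\pm$ and all its derivatives decay rapidly at $\pm\infty$, locally uniformly in $t$. If $u$ and $u_\xi$ are bounded on this interval, then the interval is $\R$.
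\end{lemma}
\begin{proof}
This is the energy method of \cite{TF}; see \cite{MT} for much lower regularity. Put $\tilde w=\chi_-w_-+\chi_+w_+$ and $p=u-\tilde w$. Then
\[
p_t=\ii p_{\xi\xi}+cp_\xi-2\big(|u|^2u-|\tilde w|^2\tilde w\big)_\xi+e,
\]
where $e$ is smooth and compactly supported in $\xi$. Apply $\partial_\xi^j$, multiply by $\partial^j_\xi\bar p$ and take real parts. The nonlinear terms with $j+1$ derivatives of $p$ become $-2|u|^2\partial_\xi|\partial_\xi^jp|^2$ and $-\Re\big(u^2\partial_\xi(\partial_\xi^j\bar p)^2\big)$, and we integrate them by parts. Moser's inequalities for the other terms give
\[
\Big|\frac d{dt}\|p\|_{H^j}^2\Big|\le C_j\big(\|p\|_{W^{1,\infty}}\big)\big(1+\|p\|_{H^j}^2\big),\qquad j\ge2 .
\]
The upper bound is uniform under parabolic regularization. This gives existence in all $H^j$ on a common interval, and the continuation criterion. The same computation for a difference in $L^2$ gives uniqueness.

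With bounded approximations of the weight $\langle\xi\rangle^l$, it also gives, on compact time intervals,
\[
\Big|\frac d{dt}\|\langle\xi\rangle^lp\|_{H^j}^2\Big|\le C\big(1+\|\langle\xi\rangle^lp\|_{H^j}^2+\|\langle\xi\rangle^{l-1}p\|_{H^{j+1}}^2\big).
\]
Induction on $l$ proves the rapid decay.
\end{proof}

\subsection{Propagators of the Lax pair}
\begin{lemma}\label{lem:prop}
For smooth solutions with $|u|\le C_0$ and $|\lambda|\le C_0$,
\[
\|\Phi(\xi,t)\Phi(\xi',t')^{-1}\|\le Ce^{C(|\xi-\xi'|+|t-t'|)},
\]
where $C$ depends only on $C_0$. If the difference of two sequences of such solutions tends to zero locally uniformly, so does the difference of their fundamental matrices.
\end{lemma}
\begin{proof}
Both claims are clear for the spatial propagator $Y(\xi,t)=\Phi(\xi,t)\Phi(0,t)^{-1}$. Choose $\chi\in C_c^\infty(\R)$ with $\chi\ge0$ and integral one. Take its support so close to $0$ that $A(t)=\int\chi Y\,d\xi$ satisfies $\|A-I\|\le\frac12$. Integration by parts shows that $\Psi=\int\chi\Phi\,d\xi=A\Phi(0,t)$ solves $\Psi_t=BA^{-1}\Psi$, where
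\[
B=\int\Big(\chi(4\zeta-2\nu+c)U-2\ii\lambda\sigma_3Q(\chi'+\chi U)\Big)Y\,d\xi .
\]
No derivative of $u$ occurs in $A$ or $B$. Gronwall's inequality and translation invariance give both claims.
\end{proof}

\subsection{Two facts from function theory}
\begin{lemma}\label{lem:mean}
If $F$ is holomorphic for $|\zeta-\zeta'|<\rho$ and $|F|\le A|\Im\zeta|^{-p}$ there, with $p\ge0$, then $|F(\zeta')|\le C_pA\rho^{-p}$.
\end{lemma}
\begin{proof}
The function $\ln|F|$ is subharmonic, and the mean of $-\ln|\Im\zeta|$ over the disc is at most $-\ln\rho+C$.
\end{proof}

For a stable background, the harmonic measure of $\Omega$ satisfies
\begin{equation}\label{harm}
d\omega_\zeta(s)\le C\,\frac{ds}{\sqrt{R(s)}},\qquad s\in\Sigma,
\end{equation}
locally uniformly in $\zeta\in\Omega$. Indeed, a real M\"obius map sending a point of a gap to infinity transforms $\Sigma\cup\{\infty\}$ into two compact intervals. The harmonic measure at infinity is their equilibrium measure. Its density is the modulus of a linear polynomial divided by the square root of the modulus of the quartic vanishing at the endpoints. Transforming back and using Harnack's inequality gives \eqref{harm}. We refer to \cite{Ra} for the maximum principle and the other properties of harmonic measure used above.

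\end{document}
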